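\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{{\mathbb R}}
\newcommand{\Complex}{{\mathbb C}}
\newcommand{\Integral}{{\mathbb Z}}
\newcommand{\Expect}{{\mathbb E}}
\newcommand{\ud}{{\mathrm d}}
\newcommand{\ui}{{\mathbf i}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Isom}{Isom}

\title[Periodic Schr\"odinger operators on hyperbolic 3--space]{Absence of eigenvalues for periodic Schr\"odinger operators on hyperbolic 3--space}
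\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a real, uniformly locally square integrable potential on hyperbolic $3$--space, periodic with respect to an arbitrary lattice. We show that $-\Delta+V$ has no $L^2$ eigenfunction at any energy. No smallness or extra symmetry of $V$ is assumed. This is the hyperbolic counterpart of Thomas's theorem on the absence of flat bands in Euclidean $3$--space. It follows that the universal cover of a closed hyperbolic $3$--manifold has no point spectrum for any metric in the hyperbolic conformal class of the manifold. More generally, the density of states of a stationary random potential has no atoms. The proof carries Y.~Liu's convexity principle for twisted Fuglede--Kadison determinants from scalar twists to representations of right-angled Artin groups.
\end{abstract}

\maketitle

\section{Introduction}

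Let $X$ be the hyperbolic $3$--space, with Laplace--Beltrami operator $\Delta\leq0$. Given a lattice $\Gamma$ of $\Isom(X)$, any real $\Gamma$--invariant function $V$ defines a \emph{periodic Schr\"odinger operator}
$$H\,=\,-\Delta+V$$
on $L^2(X)$. A basic problem is to decide whether such an operator can have eigenvalues, or \emph{flat bands}. The following facts are known in related settings:
\begin{enumerate}
\item On Euclidean $3$--space, a periodic Schr\"odinger operator with a locally square integrable potential has no eigenvalues, by Thomas \cite{Thomas}. See \cite{Kuchment} for later developments.
\item The problem for covering spaces of compact manifolds was studied by Kobayashi, Ono, and Sunada \cite{KOS}, who found that eigenvalues can occur.
\item Eigenvalues also occur in negatively curved settings. Examples are periodic operators on trees \cite{Aomoto,BGM} and the Laplacian on $1$--forms of the hyperbolic plane.
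\item On Hadamard manifolds, eigenvalues have been excluded under convexity or pinching conditions \cite{Xavier,DG}, under asymptotic conditions at infinity \cite{Mazzeo}, and for special classes of metrics \cite{BMP}.
\end{enumerate}
Thomas's argument rests on the Floquet transform, which has no usable substitute for $\Gamma$. The methods in (4) do not apply to a large potential that has no decay at infinity. To our knowledge, the problem on $X$ has remained open even for smooth potentials and cocompact lattices. We solve it for the following class of potentials.

\begin{definition}\label{def-stationary}
Let $\Gamma$ be a lattice of $\Isom(X)$ acting on a standard probability space $\Omega$ and preserving the measure. A \emph{$\Gamma$--stationary potential} is a measurable function $V:\Omega\times X\to\Real$ such that $V_{\gamma\omega}(\gamma x)=V_\omega(x)$ for all $\gamma\in\Gamma$, and
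$$\sup_{\omega\in\Omega,\ x\in X}\ \int_{B(x,1)}|V_\omega|^2\,<\,\infty.$$
It is called \emph{$\Gamma$--periodic} if $\Omega$ is a point.
\end{definition}

Bounded potentials satisfy the last condition, and so do periodic Coulomb singularities for cocompact $\Gamma$. The operators $H_\omega=-\Delta+V_\omega$ are self-adjoint on the domain of $\Delta$.

\begin{theorem}\label{main-periodic}
Let $\Gamma$ be a lattice of $\Isom(X)$ and $V$ be a $\Gamma$--periodic potential.
\begin{enumerate}
\item The operator $-\Delta+V$ on $L^2(X)$ has no eigenvalues.
\item If $\Gamma$ is cocompact and $g$ is a smooth $\Gamma$--invariant metric conformal to the hyperbolic metric, then $-\Delta_g+V$ has no eigenvalues.
\end{enumerate}
\end{theorem}

The second statement requires no condition on the curvature of $g$. We deduce Theorem \ref{main-periodic} from a statement about random potentials. The proof passes through random potentials even when $V$ is periodic.

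\begin{theorem}\label{main-stationary}
Let $\Gamma$ be a lattice of $\Isom(X)$ and $V$ be a $\Gamma$--stationary potential. For every $E\in\Real$, almost surely the equation
$$(-\Delta+V_\omega)f\,=\,Ef$$
has no nonzero distributional solution $f\in L^2(X)$. Hence the density of states measure
$$B\,\mapsto\,\mathrm{Vol}(\mathcal F)^{-1}\,\Expect\Tr\big(\one_{\mathcal F}\,\one_B(H_\omega)\,\one_{\mathcal F}\big)$$
has no atoms, where $\mathcal F$ is a fundamental domain of $\Gamma$.
\end{theorem}

For bounded potentials on $\Real^d$ with $d\leq3$, the continuity of the density of states is due to Bourgain and Klein \cite{BK}. Theorem \ref{main-stationary} gives the continuity in hyperbolic $3$--space. It covers, for example, alloy potentials with Bernoulli couplings at all energies.

\begin{remark}
We do not exclude singular continuous spectrum. We do not treat other dimensions, or metrics outside the hyperbolic conformal class.
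\end{remark}

We now describe the ingredients of the proof. The starting point is the work of Liu \cite{Liu} on $L^2$--Alexander torsion. He twists a matrix $S$ over a group ring by a character $t^\phi$, and shows that its regular Fuglede--Kadison determinant is a multiplicatively convex function of $t$. His proof goes through the regularized operators $S^*S+\epsilon$. Convexity forces the determinant to vanish for all $t$ or for none, so information obtained at a large twist can be carried back to $t=1$. This is just what a Thomas-type argument needs in the absence of a Floquet transform. The twist plays the role of the complex quasimomentum.

The first ingredient extends this principle to non-scalar twists. Attach to a finite-dimensional representation $\rho$ the von Neumann dimension $k(\rho)$ of the kernel of the $\rho$--twisted operator $H-E$. For representations of a right-angled Artin group, we prove (Theorem \ref{twistInequality})
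\begin{equation}\label{intro-ineq}
k(\rho)\,\geq\,\dim\rho\cdot k(\one).
\end{equation}
For unitary $\rho$ equality holds for a trivial reason. We pass to unipotent representations by degeneration. Any representation is then joined to the trivial one by an entire curve, whose jets at the origin are unipotent. The convexity of the regularized determinant, in its subharmonic form, carries the inequality along this curve.

For matrices over the group ring of a sofic group, the corresponding equality was asked for by L\"uck \cite{Lueck-twisting} and proved by Boschheidgen and Jaikin-Zapirain \cite{BJ}. Their theorem concerns finitely supported matrices and does not apply to differential operators. Indeed, equality fails for the Laplacian of the hyperbolic plane (Section \ref{Sec-example}).

The second ingredient is a family of large twists that can be analyzed exactly. Twisted by the $n$--th symmetric power of the standard representation of $\mathrm{SL}_2(\Complex)$, the Laplacian becomes the antiholomorphic Casimir operator, which is normal. (Non-unitary twists of the Laplacian were studied by M\"uller \cite{Mueller}.) The Plancherel formula then bounds the dimension of the twisted kernel by $O(\log n)$, whereas the representation has dimension $n+1$. This is incompatible with \eqref{intro-ineq} unless $k(\one)=0$.

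It remains to make the two ingredients meet. For the reflection group of the right-angled dodecahedron, the sum of a symmetric power and its conjugate gives a representation of a right-angled Artin group. An arbitrary lattice has no such structure. We therefore place the potential in a random position relative to the dodecahedral tiling, which makes it stationary for the reflection group. This is the usual induction between lattices of one Lie group.

Section \ref{Sec-prelim} fixes notation and recalls the facts we use. Section \ref{Sec-det} treats regularized determinants, and Section \ref{Sec-raag} proves \eqref{intro-ineq} in an abstract form. Section \ref{Sec-twisted} shows that this form applies to Schr\"odinger operators. Section \ref{Sec-holonomy} estimates the large twists. Theorems \ref{main-periodic} and \ref{main-stationary} are proved in Section \ref{Sec-mainProofs}, and Section \ref{Sec-example} contains an example.

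\section{Preliminaries}\label{Sec-prelim}

\subsection{Traces and dimensions}
Let $\mathcal M$ be a von Neumann algebra with a faithful normal semifinite trace $\tr$. The \emph{dimension} of a closed subspace whose projection lies in $\mathcal M$ is the trace of that projection. We write $\nul(S)=\dim\Ker(S)$ and $\|S\|_2^2=\tr(S^*S)$. For a finite-dimensional Hermitian space $F$, we equip $\mathcal M\otimes\End(F)$ with $\tr\otimes\Tr$, where $\Tr$ is not normalized.

We use the standard properties of dimension, cf.~\cite[Chapter 1]{Lueck-book}. In particular, invertible elements of $\mathcal M$ preserve the dimension of subspaces, and
\begin{equation}\label{triangular}
\nul\begin{pmatrix}S'&*\\0&S''\end{pmatrix}\,\leq\,\nul(S')+\nul(S'').
\end{equation}

\subsection{Right-angled Artin groups}\label{Subsec-raag}
Given a finite simple graph with vertices $1,\dots,N$ and adjacency relation $\sim$, the associated right-angled Artin group is
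$$A\,=\,\langle\,a_1,\dots,a_N\mid a_ia_j=a_ja_i\textrm{ for }i\sim j\,\rangle.$$
Denote word length by $|g|$. The group $A$ is linear \cite{DJ}, hence residually finite. The monoid with the same presentation injects into $A$ \cite{Paris}.

A \emph{representation} $\rho$ of $A$ always acts on a finite-dimensional Hermitian space, and need not be unitary. We put $\|\rho\|=\max_i\|\rho(a_i)^{\pm1}\|$, so that $\|\rho(g)\|\leq\|\rho\|^{|g|}$. The trivial one-dimensional representation is denoted by $\one$.

\subsection{The dodecahedral tiling}\label{Subsec-tiling}
Let $P\subset X$ be a compact regular dodecahedron with right dihedral angles, and $s_1,\dots,s_{12}$ be the reflections in its faces. Write $i\sim j$ if the corresponding faces share an edge. By Poincar\'e's polyhedron theorem, the reflections generate a group
$$W\,=\,\langle\,s_1,\dots,s_{12}\mid s_i^2=1,\ s_is_j=s_js_i\textrm{ for }i\sim j\,\rangle,$$
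and the translates $wP$, $w\in W$, tile $X$. Let $\Lambda$ be the kernel of the abelianization $W\to\{\pm1\}^{12}$. It is a cocompact lattice of $G=\mathrm{PSL}_2(\Complex)$. Fix a fundamental domain $D$ of $\Lambda$ consisting of $2^{12}$ tiles.

Let $A$ be the right-angled Artin group of the same graph, and $q:A\to W$ be the homomorphism $a_i\mapsto s_i$. The next lemma is a standard construction for special cube complexes, cf.~\cite{HW}.

\begin{lemma}\label{lift}
There exist a map $\ell:W\to A$ and a constant $c>0$ such that $\ell(1)=1$ and, for all $v,w\in W$ and $\lambda\in\Lambda$,
$$q(\ell(w))=w,\qquad \ell(\lambda w)=\ell(\lambda)\ell(w),\qquad |\ell(v)^{-1}\ell(w)|\leq c\,(\dist(vP,wP)+1).$$
\end{lemma}

\begin{proof}
Let $s_i$ act from the right on $A\times\{\pm1\}^{12}$ by sending $(g,e)$ to $(ga_i^{e_i},e')$, where $e'$ is $e$ with the $i$--th sign reversed. The relations of $W$ are respected. Define $\ell(w)$ to be the first coordinate of $(1,(+,\dots,+))\cdot w$. Then $q(\ell(w))=w$. The second property holds because the action commutes with left multiplication by $A$, and $\Lambda$ fixes the signs. Finally, $|\ell(v)^{-1}\ell(w)|$ is at most the word length of $v^{-1}w$ in $W$, so the \v Svarc--Milnor lemma gives the estimate.
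\end{proof}

\subsection{Covariant operators}\label{Subsec-covariant}
Suppose that $\Lambda$ acts on a standard probability space $\Omega$ preserving the measure. Let $\mathcal M$ be the algebra of essentially bounded measurable families $T=(T_\omega)$ of operators on $L^2(X)$ which are \emph{covariant}. This means that $T_{\lambda\omega}$ is the conjugate of $T_\omega$ by the translation $\lambda$. It is a von Neumann algebra, isomorphic to $(L^\infty(\Omega)\rtimes\Lambda)\,\bar\otimes\,\mathcal B(L^2(D))$. It has the faithful normal semifinite trace
$$\tr(T)\,=\,\Expect\Tr(\one_DT_\omega\one_D),$$
cf.~\cite{LPV}. Elements of $\mathcal M\otimes\End(F)$ are the covariant families on $L^2(X;F)$, where $\Lambda$ acts by translation only.

\subsection{Harmonic analysis on $\mathrm{PSL}_2(\Complex)$}\label{Subsec-harmonic}
Let $K=\mathrm{PSU}(2)$ be the stabilizer of a point $o\in X$. Normalize Haar measure on $G$ so that it projects to the volume of $X=G/K$. For the Pauli matrices $\sigma_1,\sigma_2,\sigma_3$, put
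$$(\bar\partial_j\Phi)(g)\,=\,\frac{\partial}{\partial\bar\zeta}\Big|_{\zeta=0}\Phi(g\exp(\zeta\sigma_j)),\qquad C\,=\,\bar\partial_1^2+\bar\partial_2^2+\bar\partial_3^2.$$
The bi-invariant operator $C$ is the antiholomorphic Casimir operator. It commutes with multiplication by holomorphic functions on $G$. The point $\exp(\zeta\sigma_j)o$ depends only on $\mathrm{Re}\,\zeta$, and for $j=1,2,3$ it traces three orthogonal geodesics at speed $2$. Therefore
\begin{equation}\label{casimir}
C\big(g\mapsto f(go)\big)\,=\,\big(g\mapsto(\Delta f)(go)\big)
\end{equation}
for every distribution $f$ on $X$.

For $m\in2\Integral$ and $\nu>0$, let $\pi_{m,\nu}$ be the unitary principal series representation induced from the character $\mathrm{diag}(z,z^{-1})\mapsto(z/|z|)^m|z|^{\ui\nu}$. For even $n\geq0$, let $\varsigma_n$ be the holomorphic representation of $G$ on $F_n=\mathrm{Sym}^n\Complex^2$, with a $K$--invariant inner product. We use the following classical facts \cite[Chapters II, VIII, XI]{Knapp}:
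\begin{itemize}
\item The Plancherel measure of $G$ is carried by the $\pi_{m,\nu}$, and equals $c_0(m^2+\nu^2)\,\ud\nu$ for a constant $c_0>0$.
\item The operator $C+1$ acts on $\pi_{m,\nu}$ by the scalar $\chi(m,\nu)=(\ui\nu-m)^2/4$. In particular, $|\chi(m,\nu)|=(m^2+\nu^2)/4$.
\item The space of $K$--invariants in $\pi_{m,\nu}\otimes F_n$ has dimension $1$ if $|m|\leq n$, and $0$ otherwise.
\end{itemize}
Thus $C+1$ defines a normal operator on $L^2(G)$, namely multiplication by $\chi$ after the Plancherel transform. Its domain contains every $\Phi\in L^2(G)$ for which the distribution $(C+1)\Phi$ lies in $L^2(G)$, as one sees by convolving with an approximate identity.

Consider the space of sections of the homogeneous bundle with fiber $F_n$:
$$\mathcal H_n\,=\,\{\Phi\in L^2(G;F_n)\,:\,\Phi(gk)=\varsigma_n(k)^{-1}\Phi(g)\textrm{ for }k\in K\}.$$
Let $\beta$ be a bounded Borel function on $\Complex$ such that
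$$I_n(\beta)\,=\,c_0\sum_{m\in2\Integral,\ |m|\leq n}\int_0^\infty|\beta(\chi(m,\nu))|^2(m^2+\nu^2)\,\ud\nu$$
is finite. On $\mathcal H_n$, the operator $\beta(C+1)$ is a convolution. Its Fourier transform is $\beta(\chi)$ times the projection onto the $K$--invariants. By the Plancherel formula, its integral kernel $\kappa(x,y)$ on $X\times X$ satisfies
\begin{equation}\label{plancherel}
\int_X\|\kappa(x,y)\|_{\mathrm{HS}}^2\,\ud x\,=\,I_n(\beta)\qquad\textrm{for all }y\in X.
\end{equation}

\section{Regularized Fuglede--Kadison determinant}\label{Sec-det}

In this section, $\mathcal N$ is a von Neumann algebra with a finite faithful normal trace. For $S\in\mathcal N$, denote by $\mu_S$ the spectral measure of $S^*S$ with respect to the trace, so that $\nul(S)=\mu_S(\{0\})$. For $\epsilon>0$, the Fuglede--Kadison determinant of $S^*S+\epsilon$ is
$$\mathrm{det}_\epsilon(S)\,=\,\exp\int\log(x+\epsilon)\,\ud\mu_S(x).$$
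By dominated convergence,
\begin{equation}\label{nullityLimit}
\lim_{\epsilon\to0+}\frac{\log\mathrm{det}_\epsilon(S)}{\log\epsilon}\,=\,\nul(S).
\end{equation}
The quotient is uniformly bounded for $\epsilon\leq1/2$ and for $S$ in a bounded set.

\begin{lemma}\label{semicontinuous}
If finite measures $\mu_j$ on a fixed interval $[0,M]$ converge to $\mu$ in moments, then $\limsup\mu_j(\{0\})\leq\mu(\{0\})$. In particular, nullity is upper semicontinuous on $\mathcal N$ in the norm topology.
\end{lemma}

\begin{proof}
The measures converge weakly, and $\{0\}$ is closed.
\end{proof}

The next lemma is the form of Liu's convexity that we need. When the determinant depends only on $|z|$, as it does for a scalar twist, the lemma says that it is multiplicatively convex. Subharmonicity of Fuglede--Kadison determinants goes back to Brown \cite{Brown}.

\begin{lemma}\label{subharmonic}
If $z\mapsto S(z)\in\mathcal N$ is holomorphic, then $\log\mathrm{det}_\epsilon(S(z))$ is subharmonic for every $\epsilon>0$.
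\end{lemma}

\begin{proof}
Put $Y=(S^*S+\epsilon)^{-1}$ and $S'=\partial_zS$. The function $f=\tr\log(S^*S+\epsilon)$ is smooth, and $\partial_zf=\tr(YS^*S')$. Since $\partial_{\bar z}Y=-YS'^*SY$, we obtain
$$\partial_{\bar z}\partial_zf\,=\,\tr\big(YS'^*(1-SYS^*)S'\big)\,=\,\epsilon\tr\big(YS'^*(SS^*+\epsilon)^{-1}S'\big).$$
The last expression is the trace of a product of two positive operators, so it is nonnegative.
\end{proof}

Denote by $J_m$ the nilpotent Jordan block of size $m$. The following proposition bounds the nullity at $z=1$ in terms of the jets at $z=0$.

\begin{proposition}\label{jets}
Let $r>1$, and let $S(z)=\sum_{j\geq0}c_jz^j$ with $c_j\in\mathcal N$ and $\sum\|c_j\|(2r)^j<\infty$. Write $S(rJ_m)=\sum c_j\otimes(rJ_m)^j$. Then
$$\nul(S(1))\,\geq\,\frac{r-1}{r+1}\cdot\limsup_{m\to\infty}\frac{\nul(S(rJ_m))}{m}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{subharmonic},
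$$\log\mathrm{det}_\epsilon(S(1))\,\leq\,\int_0^{2\pi}\frac{r^2-1}{|re^{\ui\theta}-1|^2}\,\log\mathrm{det}_\epsilon(S(re^{\ui\theta}))\,\frac{\ud\theta}{2\pi}.$$
Divide by $\log\epsilon<0$ and let $\epsilon\to0+$, using \eqref{nullityLimit} and bounded convergence. Nullities are nonnegative and the Poisson kernel is at least $(r-1)/(r+1)$. Hence
\begin{equation}\label{poisson}
\nul(S(1))\,\geq\,\frac{r-1}{r+1}\int_0^{2\pi}\nul(S(re^{\ui\theta}))\,\frac{\ud\theta}{2\pi}.
\end{equation}

Consider a fixed word in $J_m$ and $J_m^*$. As $m\to\infty$, its normalized trace tends to $1$ if the two letters occur equally often, and it is $0$ otherwise. The limit is the mean of the same word in $e^{\ui\theta}$ and $e^{-\ui\theta}$. Since $\|J_m\|\leq1$ and $\sum\|c_j\|r^j<\infty$, it follows that
$$\frac1m\,\mu_{S(rJ_m)}\ \longrightarrow\ \int_0^{2\pi}\mu_{S(re^{\ui\theta})}\,\frac{\ud\theta}{2\pi}$$
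in moments, with uniformly bounded supports. By Lemma \ref{semicontinuous}, the integral in \eqref{poisson} is at least $\limsup\nul(S(rJ_m))/m$.
\end{proof}

\section{Twists by representations of right-angled Artin groups}\label{Sec-raag}

In this section, $A$ is an arbitrary right-angled Artin group.

\begin{definition}\label{def-nullity}
A function $k$ from the representations of $A$ to $[0,+\infty)$ is a \emph{nullity function} if the following holds for every $b\geq1$. There exist a von Neumann algebra $\mathcal N$ with a finite faithful normal trace, and elements $S_g\in\mathcal N$ with $\sum_{g\in A}\|S_g\|\,b^{|g|}<\infty$, such that
$$k(\rho)\,=\,\nul\Big(\sum_{g\in A}S_g\otimes\rho(g)\Big)\qquad\textrm{whenever }\|\rho\|\leq b.$$
\end{definition}

\begin{theorem}\label{twistInequality}
Let $k$ be a nullity function such that $k(\sigma)=\dim\sigma\cdot k(\one)$ for every unitary representation $\sigma$. Then for every representation $\rho$ of $A$,
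$$k(\rho)\,\geq\,\dim\rho\cdot k(\one).$$
\end{theorem}

We fix such a function $k$ until the end of the section.

\begin{lemma}\label{basic}\
\begin{enumerate}
\item The function $k$ is additive on direct sums, and takes equal values on isomorphic representations.
\item If $\rho'$ is a subrepresentation of $\rho$, then $k(\rho)\leq k(\rho')+k(\rho/\rho')$.
\item If $\rho_j\to\rho$ on a fixed space, then $\limsup k(\rho_j)\leq k(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case, choose $b$ to bound the norms of all the representations involved. Isomorphic representations give similar operators, which proves (1). Statement (2) follows from \eqref{triangular}. In (3), the operators converge in norm by dominated convergence, so Lemma \ref{semicontinuous} applies.
\end{proof}

\subsection{Unipotent twists}
Consider the graded algebra
$$\mathcal R\,=\,\Complex\langle x_1,\dots,x_N\rangle\,/\,(x_ix_j-x_jx_i\,:\,i\sim j).$$
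Every finite-dimensional $\mathcal R$--module $M$ is a representation of $A$ by $a_i\mapsto\exp(x_i)$, and we write $k(M)$ for the value of $k$ on it. This is the Magnus expansion of $A$, cf.~\cite{DK}. We call $M$ \emph{nilpotent} if it is annihilated by the ideal $\mathcal R_{\geq m}$ of terms of degree at least $m$, for some $m$.

\begin{lemma}\label{hermitianModel}
For every $m\geq1$, there exist a finite-dimensional Hermitian space $F$ and Hermitian operators $Y_1,\dots,Y_N$ on $F$ with the following properties. The operators $Y_i$ and $Y_j$ commute whenever $i\sim j$. Moreover, $\mathcal R/\mathcal R_{\geq m}$ embeds into the module $F\otimes\Complex^m$ on which $x_i$ acts as $Y_i\otimes J_m$.
\end{lemma}

\begin{proof}
Choose a finite quotient $Q$ of $A$ into which the ball of radius $m$ injects. Let $F=\ell^2(Q)$, and let $Y_i$ be left multiplication by $a_i+a_i^{-1}$. These operators are Hermitian and commute as required. Identify $\Complex^m$ with $\Complex[z]/(z^m)$, so that $J_m$ is multiplication by $z$. For $p\in\mathcal R$ with homogeneous parts $p_j$, we have
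$$p\cdot(\delta_1\otimes1)\,=\,\sum_{j<m}p_j(Y_1,\dots,Y_N)\delta_1\otimes z^j.$$
It suffices to show that $p_j(Y_1,\dots,Y_N)\delta_1\neq0$ if $p_j\neq0$ and $j<m$.

This vector is the image in $\Complex Q$ of $p_j(a_1+a_1^{-1},\dots,a_N+a_N^{-1})\in\Complex A$, which is supported in the ball of radius $j$. The part of that element with total exponent sum $j$ is $p_j(a_1,\dots,a_N)$. It is nonzero because $\mathcal R$ is the algebra of the positive monoid, which injects into $A$. By the choice of $Q$, the image in $\Complex Q$ is nonzero as well.
\end{proof}

\begin{proposition}\label{unipotent}
For every finite-dimensional nilpotent $\mathcal R$--module $M$,
$$k(M)\,=\,\dim M\cdot k(\one).$$
\end{proposition}

\begin{proof}
A nilpotent module has a composition series with trivial factors. By Lemma \ref{basic} (2),
\begin{equation}\label{upper}
k(M)\,\leq\,\dim M\cdot k(\one).
\end{equation}
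Call $M$ \emph{full} if equality holds. Direct sums of full modules are full. If $M'$ is a submodule of a full module $M$, then
$$\dim M\cdot k(\one)\,\leq\,k(M')+k(M/M').$$
In view of \eqref{upper}, both $M'$ and $M/M'$ are full. Every finite-dimensional nilpotent module is a quotient of a finite direct sum of copies of some $\mathcal R/\mathcal R_{\geq m}$. So it suffices to show that the module $F\otimes\Complex^m$ of Lemma \ref{hermitianModel} is full.

For $\delta>0$, the matrix $Z_\delta=J_m+\ui\delta\,\mathrm{diag}(1,\dots,m)$ has distinct imaginary eigenvalues. The representation $a_i\mapsto\exp(Y_i\otimes Z_\delta)$ is therefore isomorphic to the direct sum of the unitary representations $a_i\mapsto\exp(\ui\delta jY_i)$, for $j=1,\dots,m$. The value of $k$ on it is $m\dim F\cdot k(\one)$. Letting $\delta\to0$ and applying Lemma \ref{basic} (3), we obtain $k(F\otimes\Complex^m)\geq m\dim F\cdot k(\one)$.
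\end{proof}

\subsection{General twists}

\begin{proof}[Proof of Theorem \ref{twistInequality}]
Choose a logarithm $L_i$ of $\rho(a_i)$ which is a polynomial in $\rho(a_i)$. Then $L_i$ and $L_j$ commute for $i\sim j$. Hence every square matrix $Z$ defines a representation
$$\rho_Z(a_i)\,=\,\exp(L_i\otimes Z).$$
For scalars $z$, this is an entire curve of representations from a trivial representation $\rho_0$ to $\rho_1=\rho$.

Fix $r>1$, and put $b=\exp(2r\max_i\|L_i\|)$. Take $\mathcal N$ and $S_g$ as in Definition \ref{def-nullity}. Multiplying exponential series gives
$$\rho_Z(g)=\sum_{j\geq0}c_j(g)\otimes Z^j,\qquad \sum_{j\geq0}\|c_j(g)\|(2r)^j\leq b^{|g|},$$
with coefficients $c_j(g)$ independent of $Z$. Put $c_j=\sum_gS_g\otimes c_j(g)$ and $S(z)=\sum c_jz^j$. Then $\sum\|c_j\|(2r)^j<\infty$, and
$$k(\rho)=\nul(S(1)),\qquad k(\rho_{rJ_m})=\nul(S(rJ_m)).$$
The representation $\rho_{rJ_m}$ comes from the nilpotent module on which $x_i$ acts as $L_i\otimes rJ_m$. By Proposition \ref{unipotent}, we have $k(\rho_{rJ_m})=m\dim\rho\cdot k(\one)$. Proposition \ref{jets} now yields
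$$k(\rho)\,\geq\,\frac{r-1}{r+1}\,\dim\rho\cdot k(\one).$$
Neither $k(\rho)$ nor $k(\one)$ depends on $r$, so we may let $r\to\infty$.
\end{proof}

\section{Twisted Schr\"odinger operators}\label{Sec-twisted}

From now on, $A$ is the group of Subsection \ref{Subsec-tiling}. In this section and the next, we fix a $\Lambda$--stationary potential $V$ and an energy $E\in\Real$.

Given a representation $\rho$ of $A$ on $F$, define $\Theta_\rho:X\to\mathrm{GL}(F)$ almost everywhere by
$$\Theta_\rho(x)\,=\,\rho(\ell(w))\qquad\textrm{for }x\in wP.$$
The \emph{twisted eigenspace} is
$$\mathcal K_\rho(\omega)\,=\,\{\,u\in L^2(X;F)\,:\,(-\Delta+V_\omega-E)(\Theta_\rho u)=0\,\}.$$
The equation is understood componentwise in the sense of distributions. This makes sense because $V_\omega\Theta_\rho u$ is locally integrable.

\begin{theorem}\label{isNullity}
The projections onto $\mathcal K_\rho(\omega)$ form an element of $\mathcal M\otimes\End(F)$. Its trace $k(\rho)$ is a nullity function, and $k(\sigma)=\dim\sigma\cdot k(\one)$ for every unitary $\sigma$.
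\end{theorem}

The proof occupies the rest of the section. Fix $b\geq1$.

\subsection{A weighted algebra}
For $T\in\mathcal M$ and $g\in A$, define
$$T_g\,=\,\sum_{\ell(v)^{-1}\ell(w)=g}\one_{vP}\,T\,\one_{wP}.$$
Each of $v,w$ determines the other in this sum, since $v^{-1}w=q(g)$. So $\|T_g\|$ is the supremum of the norms of the blocks that occur. By Lemma \ref{lift}, the set of pairs is $\Lambda$--invariant, so $T_g\in\mathcal M$. We say that $T$ has degree $g$ if $T=T_g$. Degrees multiply under composition. Hence
$$\mathcal A_b\,=\,\Big\{T\in\mathcal M\,:\,\|T\|_b=\sum_{g\in A}\|T_g\|\,b^{|g|}<\infty\Big\}$$
is a unital Banach algebra. For $\|\rho\|\leq b$, the map
$$T\,\mapsto\,T^\rho=\sum_{g\in A}T_g\otimes\rho(g)$$
is a unital homomorphism $\mathcal A_b\to\mathcal M\otimes\End(F)$. If $T$ has an integral kernel $T(x,y)$, then $T^\rho$ has the kernel $T(x,y)\,\Theta_\rho(x)^{-1}\Theta_\rho(y)$.

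For $\mu>0$, the inverse of $L_\mu=-\Delta-1+\mu^2$ has the kernel
$$R(x,y)\,=\,\frac{e^{-\mu\dist(x,y)}}{4\pi\sinh\dist(x,y)}.$$
Put $U=V-E+1-\mu^2$, so that $-\Delta+V-E=L_\mu+U$. Let $T$ be the family of integral operators with kernels $R(x,y)U_\omega(y)$. We fix $\mu>c\log(24b)+1$, where $c$ is the constant of Lemma \ref{lift}.

\begin{lemma}\label{compact}
The family $T$ belongs to $\mathcal A_b$. There is a projection $\Pi\in\mathcal M$ of finite trace and of degree $1\in A$ such that $\|(1-\Pi)T\|_b\leq1/2$.
\end{lemma}

\begin{proof}
The function $1/\sinh\dist(\cdot,y)$ is square integrable over each tile, uniformly in the tile and in $y$. Therefore
$$\sup_{y\in wP}\|R(\cdot,y)\|_{L^2(vP)}\,\leq\,\mathrm{const}\cdot e^{-\mu\dist(vP,wP)}.$$
The norms $\|U_\omega\|_{L^2(wP)}$ are uniformly bounded. Estimating each block by its Hilbert--Schmidt norm and using Lemma \ref{lift}, we obtain $\|T_g\|\leq\mathrm{const}\cdot e^{-\mu|g|/c}$. At most $24^j$ elements of $A$ have length $j$, so $T\in\mathcal A_b$.

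Let $\Pi_j$ be finite-rank projections on $L^2(P)$ that increase to the identity. Extend them to $L^2(X)=\bigoplus_wL^2(wP)$ using the action of $W$. The extensions lie in $\mathcal M$ and have finite trace and degree $1$. Since $R$ and $\Pi_j$ are $W$--invariant,
$$\|((1-\Pi_j)T)_g\|\,\leq\,\mathrm{const}\cdot\sup_{y\in q(g)P}\|(1-\Pi_j)R(\cdot,y)\|_{L^2(P)}.$$
The map $y\mapsto R(\cdot,y)\in L^2(P)$ is continuous, so it takes the tile $q(g)P$ to a compact set. Thus the right-hand side tends to $0$ for each $g$. By dominated convergence, $\|(1-\Pi_j)T\|_b\to0$.
\end{proof}

\begin{lemma}\label{kernel}
If $\|\rho\|\leq b$, then $\mathcal K_\rho(\omega)=\Ker(1+T_\omega^\rho)$.
\end{lemma}

\begin{proof}
Put $\alpha=c\log b$, so that $\mu>\alpha+1$. By Lemma \ref{lift}, we have $\|\Theta_\rho(x)\|\leq\mathrm{const}\cdot e^{\alpha\dist(o,x)}$. For $u\in L^2(X;F)$, write $f=\Theta_\rho u$ and $f'=\Theta_\rho(1+T^\rho_\omega)u$. Then
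$$f'(x)\,=\,f(x)+\int_XR(x,y)U_\omega(y)f(y)\,\ud y.$$
Pair this identity with $L_\mu\varphi$ for a test function $\varphi$. Fubini's theorem applies since $\mu>\alpha$, and it gives
$$L_\mu f'\,=\,(-\Delta+V_\omega-E)f.$$
So $f'=0$ implies $u\in\mathcal K_\rho(\omega)$.

Conversely, suppose $u\in\mathcal K_\rho(\omega)$, so that $L_\mu f'=0$. Then $f'$ is smooth. Its mean over the sphere of radius $t$ about $x$ solves the radial equation, and hence equals
$$\frac{\sinh\mu t}{\mu\sinh t}\,f'(x).$$
If $f'(x)\neq0$, the mean of $f'$ over the ball of radius $t$ about $x$ therefore grows like $e^{(\mu-1)t}$. On the other hand, $f'\in\Theta_\rho L^2(X;F)$, so the Cauchy--Schwarz inequality bounds this mean by $O(e^{\alpha t})$. As $\mu-1>\alpha$, we conclude that $f'=0$.
\end{proof}

\subsection{Reduction to finite trace}

\begin{proof}[Proof of Theorem \ref{isNullity}]
The first assertion follows from Lemma \ref{kernel}. By Lemma \ref{compact}, the element $B=1+(1-\Pi)T$ is invertible in $\mathcal A_b$, and
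$$(1+T)B^{-1}\,=\,1+\Pi TB^{-1}.$$
Put $S=\Pi+\Pi TB^{-1}\Pi\in\mathcal A_b$. Its components $S_g$ lie in $\mathcal N=\Pi\mathcal M\Pi$, on which the trace is finite.

Suppose $\|\rho\|\leq b$. The kernel of $1+(\Pi TB^{-1})^\rho$ is contained in the range of $\Pi\otimes1$. It is therefore the kernel of $S^\rho$ on that range. The invertible operator $B^\rho$ maps $\mathcal K_\rho=\Ker(1+T^\rho)$ onto this space. Hence
$$k(\rho)\,=\,\nul\Big(\sum_{g\in A}S_g\otimes\rho(g)\Big),$$
with the nullity computed in $\mathcal N\otimes\End(F)$. Since $b$ was arbitrary, $k$ is a nullity function.

If $\sigma$ is unitary, then $\Theta_\sigma$ is a unitary multiplication operator, and $\mathcal K_\sigma=\Theta_\sigma^{-1}(\mathcal K_{\one}\otimes F)$. Conjugation by $\Theta_\sigma$ commutes with $\one_D$, so it does not change the quantity $\Tr(\one_D\,\cdot\,\one_D)$. Thus $k(\sigma)=\dim F\cdot k(\one)$.
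\end{proof}

\section{Twists by symmetric powers of the holonomy}\label{Sec-holonomy}

For even $n$, let $\hat\varsigma_n$ be the representation of $\Isom(X)$ induced from the representation $\varsigma_n$ of the index-two subgroup $G$. A suitable reflection acts on $G$ by complex conjugation, so $\hat\varsigma_n$ restricts to $\varsigma_n\oplus\bar\varsigma_n$ on $G$. We use the direct sum inner product. Define a representation of $A$, of dimension $2(n+1)$, by
$$\rho^{(n)}\,=\,\hat\varsigma_n\circ q.$$

\begin{theorem}\label{logBound}
There is a constant $M$, depending only on $V$ and $E$, such that $k(\rho^{(n)})\leq M\log(n+2)$ for all even $n\geq0$.
\end{theorem}

We first record a standard regularity estimate.

\begin{lemma}\label{regularity}
For every $\rho$ and every $u\in\mathcal K_\rho(\omega)$, we have $V_\omega u\in L^2(X;F)$.
\end{lemma}

\begin{proof}
Suppose that $\Delta f=(V_\omega-E)f$ locally, and that $f$ is locally in $L^p$ with $p\geq2$. The right-hand side is locally in $L^{p_0}$, where $1/p_0=1/p+1/2$. The Green function has a singularity of order $\dist^{-1}$. By Young's inequality, $f$ is locally in $L^{p'}$ whenever $1/p'>1/p-1/6$, where $p'=\infty$ is allowed. After finitely many steps, we obtain the interior estimate
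$$\|f\|_{L^\infty(wP)}\,\leq\,\mathrm{const}\cdot\|f\|_{L^2(N_w)},$$
where $N_w$ is the union of the tiles that meet $wP$. The constant is independent of $w$, by the bound in Definition \ref{def-stationary}.

Apply this to $f=\rho(\ell(w))^{-1}\Theta_\rho u$. This function equals $u$ on $wP$, and it is bounded by a constant multiple of $|u|$ on $N_w$. Summing over $w$ gives $\sum_w\|u\|^2_{L^\infty(wP)}<\infty$. The lemma follows, since the norms $\|V_\omega\|_{L^2(wP)}$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logBound}]
We begin by changing the gauge. Choose a measurable map $h:X\to G$ such that $h(D)$ is relatively compact and, almost everywhere,
$$h(x)o=x,\qquad h(\lambda x)=\lambda h(x)\quad\textrm{for }\lambda\in\Lambda.$$
On the tile $wP$, we have $\Theta_{\rho^{(n)}}=\hat\varsigma_n(w)$, because $q(\ell(w))=w$. Hence the matrix function $\hat\varsigma_n(h)^{-1}\Theta_{\rho^{(n)}}$ is $\Lambda$--invariant and bounded, with bounded inverse. Multiplication by it is an invertible element of $\mathcal M\otimes\End(F_n\oplus\bar F_n)$. It maps $\mathcal K_{\rho^{(n)}}$ onto the direct sum of
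$$\mathcal L(\omega)\,=\,\{\,u\in L^2(X;F_n)\,:\,(-\Delta+V_\omega-E)(\varsigma_n(h)u)=0\,\}$$
and the complex conjugate of $\mathcal L(\omega)$. Denoting by $p$ the projection onto $\mathcal L$, we obtain
$$k(\rho^{(n)})\,=\,2\tr(p).$$

Given $u\in L^2(X;F_n)$, put $f=\varsigma_n(h)u$ and $\Phi(g)=\varsigma_n(g)^{-1}f(go)$. Then $\Phi(h(x))=u(x)$. The map $u\mapsto\Phi$ is a $\Lambda$--equivariant unitary isomorphism onto $\mathcal H_n$, and it commutes with multiplication by functions on $X$. We identify the two spaces in this way. In particular, bounded functions of $C+1$ become elements of $\mathcal M\otimes\End(F_n)$.

Since $\varsigma_n(g)^{-1}$ is holomorphic in $g$, formula \eqref{casimir} gives
$$(C\Phi)(g)\,=\,\varsigma_n(g)^{-1}(\Delta f)(go).$$
Put $V'=V-E+1$. For $u\in\mathcal L(\omega)$, it follows that
\begin{equation}\label{twistedEquation}
(C+1)\Phi\,=\,V'_\omega\Phi.
\end{equation}
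The right-hand side is square integrable by Lemma \ref{regularity}. So $\Phi$ lies in the domain of the normal operator $C+1$.

Let $\beta_0$ be the indicator function of the closed unit disk, and let $\beta_1(\zeta)=(1-\beta_0(\zeta))/\zeta$, with $\beta_1(0)=0$. Write $Q_0=\beta_0(C+1)$ and $Q_1=\beta_1(C+1)$. Then $Q_0$ is a projection, and \eqref{twistedEquation} gives $(1-Q_0)\Phi=Q_1V'_\omega\Phi$.

Let $V'_j$ be equal to $V'$ where $|V'|\leq j$, and to zero elsewhere. For each $\omega$, the operators $Q_1V'_jp$ converge strongly to $(1-Q_0)p$. By Fatou's lemma,
$$\tr(p)\,=\,\|Q_0p\|_2^2+\|(1-Q_0)p\|_2^2\,\leq\,\|Q_0\|_2^2+\liminf_{j\to\infty}\|Q_1V'_j\|_2^2.$$
For a covariant operator $S$, we have $\|S\|_2^2=\Expect\|S_\omega\one_D\|^2_{\mathrm{HS}}$. Therefore \eqref{plancherel} yields
$$\tr(p)\,\leq\,\mathrm{Vol}(D)\,I_n(\beta_0)+\Big(\Expect\int_D|V'_\omega|^2\Big)\,I_n(\beta_1).$$

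It remains to estimate the two integrals, using $|\chi(m,\nu)|=(m^2+\nu^2)/4$. The first is taken over the region $m^2+\nu^2\leq4$, so it is bounded independently of $n$. For the second,
$$I_n(\beta_1)\,=\,16c_0\sum_{m\in2\Integral,\ |m|\leq n}\ \int_{\nu>0,\ m^2+\nu^2>4}\frac{\ud\nu}{m^2+\nu^2}\,\leq\,16c_0\Big(\frac12+\sum_{1\leq|m|\leq n}\frac{\pi}{2|m|}\Big).$$
This is $O(\log(n+2))$, as required.
\end{proof}

\section{Absence of eigenvalues}\label{Sec-mainProofs}

\subsection{Stationary potentials}

\begin{proof}[Proof of Theorem \ref{main-stationary}]
Suppose first that $\Gamma=\Lambda$. By Theorem \ref{isNullity}, Theorem \ref{twistInequality} applies to $k$. Together with Theorem \ref{logBound}, it gives
$$2(n+1)\,k(\one)\,\leq\,k(\rho^{(n)})\,\leq\,M\log(n+2)$$
for all even $n$. Hence $k(\one)=0$. The trace is faithful, so $\mathcal K_{\one}(\omega)=0$ almost surely. This is the assertion.

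Now let $\Gamma$ be any lattice. After passing to a subgroup of index at most two, we may assume $\Gamma\subset G$. Let $\Omega'$ be the quotient of $G\times\Omega$ by the action $\gamma\cdot(g,\omega)=(g\gamma^{-1},\gamma\omega)$ of $\Gamma$. Since $\Gamma$ is a lattice, the product measure induces a probability measure on $\Omega'$ after normalization. This measure is invariant under left multiplication by $G$. The formula
$$\tilde V_{[g,\omega]}(x)\,=\,V_\omega(g^{-1}x)$$
is well defined on $\Omega'\times X$, and gives a $\Lambda$--stationary potential. Translation by $g$ identifies the $L^2$ solutions for $V_\omega$ with those for $\tilde V_{[g,\omega]}$. By the first case, the latter vanish for almost every $[g,\omega]$. By Fubini's theorem, the former vanish for almost every $\omega$.

In particular, $\one_{\{E\}}(H_\omega)=0$ almost surely, so the density of states measure gives no mass to $E$.
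\end{proof}

\subsection{Periodic potentials}

\begin{proof}[Proof of Theorem \ref{main-periodic}]
Statement (1) is Theorem \ref{main-stationary} with $\Omega$ a point, applied to each $E\in\Real$.

For statement (2), write $g=\varphi^4g_0$, where $g_0$ is the hyperbolic metric and $\varphi$ is smooth, positive, and $\Gamma$--invariant. Denote by $\mathrm{Scal}_g$ the scalar curvature of $g$. The covariance of the conformal Laplacian reads
$$\Big(-\Delta_g+\frac18\mathrm{Scal}_g\Big)u\,=\,\varphi^{-5}\Big(-\Delta-\frac34\Big)(\varphi u).$$
Suppose that $u\in L^2(X,g)$ satisfies $(-\Delta_g+V)u=Eu$. Since $\Gamma$ is cocompact, $f=\varphi u$ lies in $L^2(X)$, and
$$-\Delta f+\varphi^4\Big(V-E-\frac18\mathrm{Scal}_g\Big)f\,=\,\frac34f.$$
The potential in this equation is $\Gamma$--periodic in the sense of Definition \ref{def-stationary}. Theorem \ref{main-stationary} gives $f=0$.
\end{proof}

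\section{Example}\label{Sec-example}

The following example is not used in the proofs. It shows that a twist can enlarge the kernel of a differential operator, and that Theorem \ref{logBound} is special to dimension three.

The definition of $\mathcal K_\rho$ makes sense on the hyperbolic plane, tiled by right-angled pentagons. Take $V=0$ and $E=0$. There are no nonzero $L^2$ harmonic functions, so $\mathcal K_{\one}=0$. For even $n\geq2$, the representation $\mathrm{Sym}^n\Complex^2$ of $\mathrm{PSL}_2(\Real)$ extends to the full isometry group. It gives a representation $\rho$ of the Artin group of the pentagon. The change of gauge in Section \ref{Sec-holonomy} identifies $\mathcal K_\rho$ with the space of harmonic $\mathrm{Sym}^n\Complex^2$--valued functions that are square integrable for the homogeneous norm.

In the upper half-plane, with coordinate $z=x+\ui y$, the vector $(z,1)^{\otimes n}$ has homogeneous norm proportional to $y^{n/2}$ at the point $z$. Consider
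$$f(z)\,=\,(z+\ui)^{-n}\,(z,1)^{\otimes n}.$$
This function is holomorphic, hence harmonic. Its squared $L^2$ norm is proportional to
$$\iint_{y>0}|z+\ui|^{-2n}\,y^{n-2}\,\ud x\,\ud y\,<\,\infty.$$
Thus $\mathcal K_\rho\neq0$ although $\mathcal K_{\one}=0$. The equality known for finitely supported matrices \cite{BJ} therefore does not extend to differential operators.

\end{document}
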